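\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title{On the homotopy classification of taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston's Euler class one conjecture predicted which extremal cohomology classes of a closed hyperbolic 3-manifold come from taut foliations. It is false, and nothing has taken its place. We give an algorithm that determines, for every closed hyperbolic 3-manifold, exactly which homotopy classes of plane fields, and hence which Euler classes, are realized by taut foliations. The main step is an effective finiteness theorem: one can construct finitely many transversely oriented branched surfaces with product complementary regions that together carry all taut foliations of the manifold.
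\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed, connected, oriented hyperbolic 3-manifold. Foliations are two-dimensional, transversely oriented and of class $C^{\infty,0}$, and a foliation is \emph{taut} if each leaf meets a closed transverse curve. Wood showed that any transversely oriented plane field on $M$ is homotopic to the tangent field of a foliation \cite{Wood}. Taut foliations are much scarcer. Thurston proved that their Euler classes lie in the unit ball of the dual Thurston norm \cite{Thurston}, and Kronheimer and Mrowka proved that their tangent fields fall into finitely many homotopy classes \cite{KM}. Neither theorem says which classes occur.

Thurston's \emph{Euler class one conjecture} proposed a partial answer, namely that every even integral class of dual norm one occurs. For the vertices of the dual ball this is a theorem of Gabai \cite{Gabai83,GY}. The conjecture was disproved by Yazdi \cite{Yazdi}, using joint work with Gabai \cite{GY}, and Liu later showed that it fails in some finite cover of every $M$ \cite{Liu}. In \cite[Section 1.2]{Yazdi}, Yazdi singled out the problem behind the conjecture, which is to classify the plane fields of taut foliations up to homotopy. He asked in particular which points of the dual ball are Euler classes, and which manifolds have a taut foliation with vanishing Euler class \cite[Questions 9.1 and 9.2]{Yazdi}. His recent survey reports that not even a conjectural description of the Euler classes is available \cite{Survey}. We give an algorithmic solution for all closed hyperbolic 3-manifolds.

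\begin{maintheorem}
There is an algorithm that takes a triangulation of a closed, oriented hyperbolic 3-manifold $M$, and returns the complete list of homotopy classes of transversely oriented plane fields on $M$ that are realized by taut foliations.
\end{maintheorem}

There is no assumption on the first Betti number.

\begin{cor}\label{cor:euler}
The subset of $H^2(M;\mathbb Z)$ consisting of Euler classes of taut foliations is computable from a triangulation of $M$. In particular, each of the following is decidable:
\begin{enumerate}
\item whether $M$ satisfies the Euler class one conjecture;
\item whether $M$ has a taut foliation with Euler class zero;
\item whether $M$ has a transversely oriented taut foliation at all.
\end{enumerate}
\end{cor}

The Main Theorem comes from a statement about isotopy classes. Call a transversely oriented branched surface $B\subset M$ a \emph{model} if its complementary regions are product sutured manifolds and it carries no null-homologous closed surface. The fibers of a neighborhood of $B$ and the fibers of the products fit together to form a non-singular vector field. We write $\xi(B)$ for a plane field transverse to it.

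\begin{thm}[Effective finiteness]\label{thm:finite}
There is an algorithm that takes a triangulation of $M$ and constructs models $B_1,\dots,B_k$ with the following property. Every taut foliation $\F$ of $M$, after being split open along countably many leaves and isotoped, is fully carried by some $B_i$ for which $\xi(B_i)$ is homotopic to $\mathrm T\F$.
\end{thm}

Two earlier results are closest to ours. Gabai proved that on a closed atoroidal 3-manifold finitely many branched surfaces carry all taut foliations, and deduced the theorem of Kronheimer and Mrowka in that case \cite{Gabai99}. As far as we know, no algorithm for constructing such a family has been given. Agol and Li gave an algorithm that decides whether a 3-manifold has a Reebless foliation \cite{AL}. It examines the laminations that are normal with respect to one triangulation. This suffices for existence, because by Brittenham \cite{Brittenham} and Gabai \cite{Gabai99} a foliation can be \emph{replaced} by a normal lamination, but it does not keep track of the plane field. We use the part of \cite{AL} that decides whether a single branched surface carries a lamination. We do not use \cite{Gabai99} or \cite{KM}, so Theorem \ref{thm:finite} also reproves their finiteness statements for taut foliations of $M$. Our method gives no bound on the running time.

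\subsection{The key new idea}

The obstacle to normalizing a foliation is already visible in the stack of saddles in a sutured solid torus, on which the counterexamples of \cite{Yazdi} are built. An attempt to normalize the stack can slide it along the core forever. In the limit the solid torus is empty, and the relative Euler class of the stack has been lost.

We therefore give up normal form. What we bound is the number of times that the transverse orientation of the leaves changes direction along the edges of a triangulation. We do run Brittenham's infinite sequence of isotopies, but only to find out where these changes persist, and we then go back to a finite stage. The persistent changes line up along a normal surface with boundary, and on its two sides the leaves have opposite transverse orientations. Thurston's index formula forces the Euler characteristic of this surface to be bounded. So if the surface is large, then most of it runs along normal tori. In a hyperbolic manifold, a branched surface that fully carries a union of tori lies inside a union of handlebodies; we deduce this from Gromov's vanishing theorem. The edges of the triangulation can be moved off those handlebodies, and then only a computable number of changes is left.

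Bounding a surface by means of the cone of normal surfaces with non-negative Euler characteristic goes back to Haken. The role of 0-efficient triangulations here is similar to their role in \cite{AL} and in Li's work on Heegaard surfaces \cite{Li07}.

\subsection{Plan of the proof}

Section \ref{sec:prelim} collects background. Section \ref{sec:runs} defines \emph{runs}, which count the changes of direction, and shows that a bound on runs gives a finite list of branched surfaces. Section \ref{sec:handlebody} proves the statement about handlebodies. Section \ref{sec:bound}, which is the heart of the paper, bounds the number of runs. In Section \ref{sec:models} the resulting branched surfaces are improved to models. The Main Theorem is deduced in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Algorithms}\label{sec:algorithms}
Graphs, surfaces and branched surfaces are given as subcomplexes of subdivisions of $M$. A piecewise linear configuration or isotopy that is known to exist can be found by exhaustive search. One can decide whether a compact 3-manifold is a disjoint union of handlebodies, and whether a sutured manifold is a product \cite{JT,Matveev}.

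One can also decide whether two plane fields are homotopic. After trivializing $\mathrm TM$ they become maps to $S^2$. Pontrjagin's classification \cite{Pontrjagin} gives an explicit list containing each homotopy class exactly once, and a search for simplicial homotopies locates each of the two maps in the list.

\subsection{Small sides and Gromov's vanishing theorem}
Since $M$ is irreducible and atoroidal, every embedded sphere or torus in $M$ bounds a ball, a solid torus, or a submanifold of a ball. We call such a region a \emph{small side}. Its fundamental group has cyclic image in $\pi_1(M)$.

\begin{thm}[Gromov {\cite[Section 3.1]{Gromov}}]\label{thm:gromov}
A closed, oriented hyperbolic $d$-manifold $X$ has no open cover of multiplicity at most $d$ by connected sets whose fundamental groups have amenable image in $\pi_1(X)$.
\end{thm}

Indeed, such a cover makes the simplicial volume vanish. In particular two small sides cannot cover $M$, so small sides with disjoint boundaries are nested or disjoint.

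\subsection{Split foliations}
By Novikov's theorem \cite{Novikov}, the leaves of a taut foliation are $\pi_1$-injective, and they lift to properly embedded planes in the universal cover $\widetilde M$. Each of these planes separates $\widetilde M$. A foliation of $M$ without torus leaves is taut \cite{Novikov,Goodman}.

Let $\F$ be taut. Choose countably many leaves with dense union, and replace each chosen leaf $L$ by $L\times[0,1]$ with the product foliation. The result is a taut foliation $\F_\lambda$ whose tangent field can be taken $C^0$-close, and so homotopic, to that of $\F$ \cite{KR}. Deleting the sets $L\times(0,1)$ leaves a nowhere dense lamination $\lambda$ without isolated leaves. We call $\lambda$ a \emph{split foliation}, and the products $L\times[0,1]$ its \emph{gaps}. Isotopies of $\lambda$ are ambient, and they carry $\F_\lambda$ along.

\subsection{The index of an annulus}
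Let $A$ be an oriented annulus whose boundary curves lie in leaves of a taut foliation $\F$, and which is transverse to $\F$ near $\partial A$. Let $\Ind(\F,A)\in\mathbb Z$ be the obstruction to extending the tangent field of $\partial A$ to a non-vanishing section of $\mathrm T\F|A$. The following is a case of Thurston's inequality.

\begin{lem}\label{lem:annulus}
$|\Ind(\F,A)|\le 2$.
\end{lem}

\begin{proof}
Suppose that the core of $A$ is null-homotopic. Then each boundary curve bounds a disk in its leaf. Capping off $A$ gives a map of a sphere, on which the Euler class vanishes, and each cap contributes $\pm1$.

Suppose that the core is essential. Put $A$ in general position with respect to $\F$, relative to a neighborhood of $\partial A$ \cite{Solodov}. The Roussarie--Thurston argument \cite{Roussarie,Thurston,Gabai00} removes all center tangencies by a homotopy supported in the interior of $A$. Namely, the circles around a center are null-homotopic, so they cannot reach $\partial A$. They end at a loop through a saddle, this loop bounds a disk in its leaf, and exchanging disks reduces the number of tangencies. Once there are no centers, the Poincar\'e--Hopf formula shows that there are no saddles. The induced foliation of $A$ then provides the section, and $\Ind(\F,A)=0$.
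\end{proof}

\subsection{Branched surfaces}
We use the standard terminology of \cite{FO,GO}. The fibered neighborhood $N(B)$ has horizontal boundary $\partial_hN(B)$ and vertical boundary $\partial_vN(B)$. A \emph{region} of $B$ is a component of $M-\operatorname{int}N(B)$. If $B$ is transversely oriented, then a region $G$ is a sutured manifold. We write $R_-(G)$ and $R_+(G)$ for the parts of $\partial G\cap\partial_hN(B)$ where the transverse orientation points into and out of $G$. Anything carried by such a $B$ is given the induced transverse orientation.

When a transversely oriented $B$ fully carries a split foliation $\lambda$, we arrange that $\partial_hN(B)\subset\lambda$. Each region then lies in a gap. The rest of the gap is an $I$-bundle made of subarcs of fibers of $N(B)$, called the \emph{interstitial bundle}.

\begin{lem}\label{lem:regions}
Let $B$ be transversely oriented and fully carry the split foliation $\lambda$.
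\begin{enumerate}
\item For each region $G$, the surfaces $R_\pm(G)$ are non-empty and have the same Euler characteristic.
\item $B$ carries no sphere, and every null-homologous closed surface carried by $B$ is a union of tori.
\item Suppose that no component of an interstitial bundle has a compact planar base. Then every region is a product, and $\xi(B)$ is homotopic to $\mathrm T\F_\lambda$, whichever product structures are used.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W=L\times[0,1]$ be a gap. Each annulus $A$ of $\partial_vN(B)$ in $W$ joins $L\times0$ to $L\times1$. The incompressible ones are simultaneously isotopic to product annuli \cite[Section 3]{Waldhausen}. A compressible one, together with a disk in $L\times0$ and a disk in $L\times1$, bounds a ball $Q_A\subset W$.

(1) Add to $G$ the balls $Q_A$ for which $A\subset\partial G$ and $G\not\subset Q_A$. The result is either a ball $Q_{A'}$, or a piece of $W$ cut out by incompressible annuli. In both cases it is a product. So $R_+(G)$ and $R_-(G)$ are obtained from homeomorphic surfaces by removing the same number of disks.

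(2) By (1) and the Poincar\'e--Hopf formula, the vector field along the fibers of $N(B)$ extends to a non-singular vector field on $M$. If $e$ is the Euler class of its normal bundle, then $\chi(S)=\langle e,[S]\rangle$ for every closed surface $S$ carried by $B$. Spheres in $M$ are null-homologous, so none is carried. A carried surface with $\chi=0$ is therefore a union of tori.

(3) By hypothesis no ball $Q_A$ contains a component of the interstitial bundle, so each $Q_A$ is a region. All other regions are cut out by incompressible annuli. Hence all regions are products.

The vector field $X$ that defines $\xi(B)$ is positively transverse to $\lambda$, and thus to $\F_\lambda$ near $\lambda$. So transversality to $\F_\lambda$ can fail only on a compact subset of finitely many gaps. In such a gap, the flow lines of $X$ define a second product structure. Choose a compact subsurface $L_0\subset L$ so that the flow lines starting outside $\operatorname{int}L_0$ are transverse to $\F_\lambda$. By \cite[Lemma 3.5]{Waldhausen}, the product structure over $L_0$ is isotopic, relative to its bottom and sides, to one that is transverse to the leaves. Thus $X$ is homotopic to a vector field positively transverse to $\F_\lambda$.
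\end{proof}

\begin{lem}\label{lem:converse}
If a model $B$ fully carries a lamination $\mu$, then $\mu$ extends, after thickening some leaves, to a taut foliation whose tangent field is homotopic to $\xi(B)$.
\end{lem}

\begin{proof}
Arrange that $\partial_hN(B)\subset\mu$. Each complementary component of $\mu$ is a union of product regions and interstitial bundles, so it is a product. Fill it with parallel leaves. This gives a foliation transverse to the vector field defining $\xi(B)$, and its leaves can be smoothed \cite{Calegari,KR}. Every leaf is parallel to a leaf of $\mu$. Tori in $M$ are null-homologous, so $B$ carries no torus. Hence there is no torus leaf, and the foliation is taut.
\end{proof}

\begin{thm}[Agol--Li, Li]\label{thm:AL}
There is an algorithm that decides whether a given model fully carries a lamination.
\end{thm}

This combines two results of \cite{AL}. For any branched surface, there is a procedure that halts exactly when it fully carries no lamination \cite[Theorem 3.6]{AL}. For a branched surface carrying no spheres or tori, a search for a laminar splitting halts exactly when it does fully carry one \cite[Theorems 2.7 and 2.8]{AL}. The second result rests on Li's theorem \cite{Li02}, which needs the lamination to be essential and not a lamination by planes. Both conditions hold here, by Lemma \ref{lem:converse} and because $M\ne T^3$.

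\subsection{Efficient triangulations}
Jaco and Rubinstein \cite{JR} give an algorithm that converts any triangulation of $M$ into a \emph{0-efficient} one. Such a triangulation has one vertex, and the link of the vertex is its only normal sphere. We fix a 0-efficient triangulation $\mathcal T$ and let $n$ be its number of tetrahedra.

\section{Runs and branched surfaces}\label{sec:runs}

\begin{definition}
A \emph{skeleton} of $M$ is a finite graph $\Theta\subset M$ together with finitely many disjoint disks, the \emph{faces}, that cut the exterior of $\Theta$ into balls, the \emph{rooms}. We extend each face across the neighborhood of $\Theta$, so that its boundary follows an edge path. A triangulation is an example.

A split foliation $\lambda$ is in \emph{general position} if it misses the vertices and is transverse to the edges and faces. It is \emph{clean} if in addition it meets each room in disks.

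Along an oriented edge $e$, each point of $e\cap\lambda$ has a sign, given by the transverse orientation. A \emph{run} is a maximal subset of $e\cap\lambda$ that has constant sign and is convex for the order on $e\cap\lambda$.
\end{definition}

The sign is locally constant on a compact set, so there are finitely many runs. Since $\lambda$ is nowhere dense, general position is achieved by a small isotopy that moves all tangencies into gaps. This need not disturb edges that are already transverse. A clean $\lambda$ meets the faces in arcs only, because a circle would lie in a sphere leaf.

The next lemma is a standard step in normalization; compare \cite{Brittenham}. We include a proof because we need to know exactly what the isotopy does to the faces.

\begin{lem}[Cleaning]\label{lem:clean}
Let $\lambda$ be in general position, and let $Y$ be a thin regular neighborhood of the union of $\Theta$ and the faces. Then $\lambda$ is isotopic to a clean $\lambda'$ such that $\lambda'\cap Y$ is an open and closed subset of $\lambda\cap Y$, and this subset stays fixed during the isotopy.
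\end{lem}

Thus each arc of $\lambda$ in a face is either left alone or deleted along with both of its endpoints.

\begin{proof}
Regard the rooms as the components of $M-\operatorname{int}Y$. Suppose that $Q$ is a ball whose boundary is the union of a disk $E$ disjoint from $\lambda$ and a disk $E'$ disjoint from $Y$. There is an isotopy, the \emph{squeeze} along $Q$, that pushes $\lambda\cap Q$ into a collar of $E'$ and fixes the rest of $\lambda$. Its effect on $\lambda\cap Y$ is to delete the open and closed subset $\lambda\cap Y\cap Q$. We use only squeezes.

Each curve $c$ of $\lambda\cap\partial Y$ bounds a disk $D_c$ in its leaf. Call $c$ \emph{bad} if $D_c$ is not contained in a room. By Reeb stability, the curves near $c$ bound disks parallel to $D_c$. So the bad curves form a compact open family, the number of curves in $D_c$ is bounded, and the maximal disks bounded by bad curves fall into finitely many disjoint packets. Here a \emph{packet} is an embedded product $D\times[0,1]$, with $\partial D\times[0,1]\subset\partial Y$, that meets $Y$ in a product and meets $\lambda$ in $D\times C$ for a compact set $C\subset(0,1)$. We treat each packet as one thick disk, and induct on the number of curves in which the thick disks meet $\partial Y$.

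If any of these curves is bad, choose a bad one $c$ that is innermost on $\partial Y$ among them. It bounds a disk in $\partial Y$ whose interior meets the thick disks only in curves that bound disks in the adjacent room. Move $c$ slightly into that room along its leaf, and push the disk into the room, past those other disks. This gives a disk $E'$ disjoint from $Y$ that meets the thick disks only along its boundary. Its boundary also bounds a copy $E$ of $D_c$, and the sphere $E\cup E'$ bounds a ball $Q$. Take $E$ on the side of the packet for which $Q$ contains the full thickness of $D_c$. Then $E$ misses $\lambda$, and we can squeeze along $Q$. This moves $D_c$ into the room. Any other part of a thick disk that lies in $Q$ is an entire thick disk, or the remainder of the one containing $D_c$. Such thick disks end up inside the room and are discarded. The number of curves has decreased.

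At the end no curve in a thick disk is bad. A surviving curve that was not bad has not become bad, since squeezes create no intersections with $Y$. Finally, no leaf lies entirely inside a room. So the lamination is clean.
\end{proof}

\begin{lem}\label{lem:list}
Given a skeleton and an integer $r$, one can construct finitely many transversely oriented branched surfaces such that each clean split foliation with at most $r$ runs is, up to isotopy, fully carried by one of them, say $B$. Moreover, $\Theta$ meets $N(B)$ in one fiber for each run, and every closed surface carried by $B$ meets $\Theta$.
\end{lem}

\begin{proof}
An edge may occur several times in the boundary of a face or of a room. We regard the corresponding occurrences of a run as different.

With respect to the boundary orientation of a face, the two ends of an arc of $\lambda$ have opposite signs. So they lie in different runs. Call two arcs in a face equivalent if they join the same two runs. Equivalent arcs are parallel and coherently oriented, and all arcs between them belong to the same class.

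The boundary of a disk of $\lambda$ in a room separates the boundary sphere of the room, so it crosses each run at most once. Call two such disks equivalent if their boundaries pass through the same cyclic sequence of arc classes. Again equivalent disks are parallel and coherently oriented, and all disks between them belong to the same class.

As in \cite{FO}, collapse each run to a point, each class of arcs to one arc, and each class of disks to one disk. The result is a transversely oriented branched surface $B$ that fully carries $\lambda$. It is determined up to isotopy by the signed runs, the arc classes and the disk classes. There are finitely many possibilities for these data, and they can be listed. Every disk of $B$ has a corner on $\Theta$, which gives the last assertion.
\end{proof}

\section{Submanifolds contained in handlebodies}\label{sec:handlebody}

\begin{lem}\label{lem:handlebody}
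Let $Z\subset M$ be a compact 3-dimensional submanifold. Suppose that $Z$ has an open cover of multiplicity at most two by connected sets whose fundamental groups have amenable image in the fundamental group of their component of $Z$.
\begin{enumerate}
\item $Z$ is contained in a disjoint union $H\subset M$ of handlebodies. In particular, any finite graph in $M$ can be isotoped off $Z$.
\item If no torus that is $\pi_1$-injective in $Z$ lies in a ball of $M$, then $H$ can be chosen with $\partial H\subset\partial Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Compress $\partial Z$ into $Z$ as far as possible. This writes $Z$ as $Z'$ with 1-handles attached, where every component of $\partial Z'$ is $\pi_1$-injective in $Z$. Restrict the cover to such a component. Theorem \ref{thm:gromov}, with $d=2$, shows that the component is a sphere or a torus.

Each component $Z_j$ of $Z'$ lies in a small side $V_j$ of one of its boundary components. For otherwise $M$ is the union of $Z_j$ and of disjoint small sides. Adding these to the cover of $Z_j$ gives a cover of $M$ of multiplicity at most three, contrary to Theorem \ref{thm:gromov}. In particular, $\pi_1(Z_j)$ has cyclic image in $\pi_1(M)$.

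Under the hypothesis of (2), each $V_j$ is a ball or a solid torus. The maximal ones among them are disjoint, and each 1-handle lies inside one of these or outside all of them. The union of the maximal $V_j$ and the outer 1-handles is the required $H$.

For (1), note that the property of lying in a disjoint union of handlebodies survives the attachment of a 1-handle. Indeed, we may add to the handlebodies thin neighborhoods of the parts of the core arc that lie outside them. So it is enough to prove (1) for any submanifold $Z'$ that is bounded by spheres and tori, and whose components have cyclic image in $\pi_1(M)$. We induct on the number of tori.

If there are no tori, then each component lies in a ball bounded by one of its boundary spheres, and these balls are nested or disjoint. Otherwise some boundary torus compresses in $M$. An innermost curve argument gives a compressing disk for $\partial Z'$ whose interior misses $\partial Z'$. If the disk lies in $Z'$, cut along it; then $Z'$ is recovered by attaching a 1-handle. If it lies outside, add its neighborhood to $Z'$. In both cases a torus becomes a sphere and the images stay cyclic, so the induction applies.

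Finally, $H$ is a regular neighborhood of a graph, and two graphs in $M$ can be made disjoint by general position.
\end{proof}

The hypothesis holds for $Z=N(B)$ whenever $B$ fully carries a union of tori. Indeed, after doubling the tori we may assume that they contain $\partial_hN(B)$. They then cut $N(B)$ into $I$-bundles whose horizontal boundaries lie in the tori. Neighborhoods of the tori, together with the interiors of the $I$-bundles, form a cover of multiplicity two with virtually abelian images.

\section{Bounding the number of runs}\label{sec:bound}

\begin{prop}\label{prop:runs}
One can compute from $\mathcal T$ an integer $r$ such that every split foliation of $M$ is isotopic to one that is in general position with respect to $\mathcal T$ and has at most $r$ runs.
\end{prop}

\begin{proof}
Isotope the split foliation to a position $\lambda_0$ with the least possible number of runs. By Lemma \ref{lem:clean} we may take $\lambda_0$ to be clean. Edges of a face or of a tetrahedron that are identified in $M$ are regarded as distinct edges of that face or tetrahedron.

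\medskip
\textbf{Step 1}: \textit{Stable curves.}
This step follows Brittenham's procedure \cite{Brittenham}. Suppose that $D$ is a disk whose interior misses the edges, and whose boundary consists of an arc $\alpha$ in an edge and an arc $\beta$ disjoint from the lamination. An isotopy supported near $D$ deletes all points of the lamination from $\alpha$. It does not change the other points on the edges. For the disks used below, it also does not change any arc in a face that has no endpoint on $\alpha$. We apply such isotopies to a clean lamination in two ways.

(a) Fix a face and one of its edges. An arc with both ends on this edge is \emph{returning}. The returning arcs form a compact open family, with finitely many outermost members. Use the half-disks cut off by slightly larger arcs. This deletes the endpoints of every returning arc.

(b) Fix a tetrahedron $\Delta$. Call a curve in $\partial\Delta$ \emph{long} if it is normal and has more than four arcs. Disjoint long curves are normally parallel, and each meets some edge twice. So the long curves of the lamination, if there are any, lie in an annulus that is bounded by the two outermost ones and is crossed twice by some edge. Let $\alpha$ be a subarc of this edge containing exactly two consecutive crossings. Both ends of $\alpha$ lie just outside the annulus, on the same side. Join them by an arc $\beta$ that runs beside the annulus in a gap, pushed into the interior of $\Delta$. Then $\alpha\cup\beta$ bounds a disk with interior in $\operatorname{int}\Delta$. This deletes a corner of every long curve.

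Perform these finitely many operations in cyclic order, forever, and clean after each one. We obtain clean laminations $\lambda_0,\lambda_1,\dots$, all isotopic. The compact sets $X_i=\lambda_i\cap\mathcal T^{(1)}$ decrease. An arc of $\lambda_i$ in a face whose endpoints both lie in $X_{i+1}$ is also an arc of $\lambda_{i+1}$. Put
\[ K=\bigcap_i X_i. \]
By minimality no run is ever deleted completely. So, by compactness, every run of $\lambda_0$ contains a point of $K$.

Call an arc in a face, or a curve in the boundary of a tetrahedron, \emph{stable} if it belongs to $\lambda_i$ for all large $i$. We claim that wherever a point $x\in K$ appears on an edge of a tetrahedron $\Delta$, it lies on a stable curve in $\partial\Delta$, and that this curve bounds a normal triangle or quadrilateral.

Lift $\Delta$ to $\widetilde M$, and follow the leaf $\ell$ through $x$ during the lifted isotopies. Since $\ell$ separates $\widetilde M$, it meets each lifted run at most once. So $\ell$ meets the edges of the lifted tetrahedron in a finite set. This set decreases with $i$, and hence is eventually constant. From then on the curve through $x$ does not change. It has no returning arc and is not long, for otherwise a later operation would delete one of its corners. This proves the claim.

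We refer to the disks bounded by stable curves as \emph{stable disks}. All their corners lie in $K$. Any finite collection of them is present in $\lambda_i$ for all large $i$. In particular, at most one type of stable quadrilateral occurs in each tetrahedron.

\medskip
\textbf{Step 2}: \textit{Folds.}
A \emph{fold} is an arc in an edge between two consecutive points of $K$ with opposite signs. There is exactly one fold between any two consecutive runs. A \emph{band} is the rectangle between two consecutive stable arcs that have the same normal type and opposite transverse orientations. A \emph{block} is the prism between two consecutive stable disks that have the same normal type and opposite transverse orientations. The vertical faces of a block are bands, and its vertical edges are folds. Let $v_t$ be the number of blocks of disk type $t$, and let $v=(v_t)$.

Along an edge of a tetrahedron, the type of the stable disks changes at most twice. Therefore:
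\begin{enumerate}[i)]
\item On each edge of a tetrahedron, all but at most two folds belong to blocks of that tetrahedron.
\end{enumerate}
In the same way, fix a face of a tetrahedron and an arc type. All but at most one of the bands of this type belong to blocks of that tetrahedron. Therefore:
\begin{enumerate}[i)]
\setcounter{enumi}{1}
\item The vector $v$ satisfies each normal matching equation with an error of at most one.
\end{enumerate}
We also have:
\begin{enumerate}[i)]
\setcounter{enumi}{2}
\item $v_t=0$ for some triangle type $t$.
\end{enumerate}
Suppose not. In each corner of each tetrahedron, take the block nearest to the vertex, and of its two triangles take the one nearer to the vertex. Each corner of this triangle is the first endpoint of the first fold, counted from the relevant end of the edge. So these triangles match across the faces and form a sphere leaf of $\lambda_i$ for large $i$. This is impossible.

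From now on, fix $i$ so large that all disks bounding blocks are present in $\lambda_i$, and write $\lambda=\lambda_i$.

\medskip
\textbf{Step 3}: \textit{The Euler characteristic.}
Let $\chi^*$ be the usual linear function on normal coordinates. A disk type with $m$ sides, whose corners lie on edges of degrees $d_1,\dots,d_m$, has coefficient $1-m/2+\sum_j1/d_j$. On closed normal surfaces $\chi^*$ equals the Euler characteristic. We claim:
\begin{enumerate}[i)]
\setcounter{enumi}{3}
\item $\chi^*(v)\ge-18n$.
\end{enumerate}

Glue the blocks along their common bands. The result is an $I$-bundle $P$ over a compact surface $\Sigma$, which is tiled by the middle disks of the blocks. Let $b$ be the number of edges in $\partial\Sigma$. Each such edge comes from a band that belongs to a block on only one side. There are $4n$ faces of tetrahedra, with three arc types each, so $b\le12n$. An interior vertex of $\Sigma$ on an edge of degree $d$ has exactly $d$ corners, and $\Sigma$ has $b$ boundary vertices. Counting cells gives
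\[ \chi(\Sigma)\le\chi^*(v)+b/2. \]

Remove a thin collar of the vertical boundary, so that $P$ is embedded in $M$. Its horizontal boundary lies in leaves. Consider a component $P_j$, with base $\Sigma_j$. By the definition of a block, the transverse orientation points out of $P_j$ along all of its horizontal boundary, or into $P_j$ along all of it. Evaluate the Euler class on the null-homologous surface $\partial P_j$. We get
\[ 0=\langle e(\F_\lambda),[\partial P_j]\rangle=\pm2\chi(\Sigma_j)+\sum_A\Ind(\F_\lambda,A), \]
where $A$ ranges over the vertical boundary annuli of $P_j$. By Lemma \ref{lem:annulus}, $|\chi(\Sigma_j)|$ is at most the number of boundary circles of $\Sigma_j$. Hence $\chi(\Sigma)\ge-b$, and $\chi^*(v)\ge-3b/2\ge-18n$.

\medskip
\textbf{Step 4}: \textit{All but a computable number of blocks lie in a union of handlebodies.}
Call a set $S$ of disk types \emph{allowed} if it contains at most one quadrilateral type in each tetrahedron and omits some triangle type. By iii), the support $S$ of $v$ is allowed. Let $\mathcal P_S$ be the rational polyhedron of non-negative vectors that are supported in $S$ and satisfy ii) and iv). Thus $v\in\mathcal P_S$. The recession cone $\mathcal C_S$ of $\mathcal P_S$ consists of the non-negative solutions of the matching equations that are supported in $S$ and have $\chi^*\ge0$.

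Let $J\subset S$ be the set of coordinates that do not vanish identically on $\mathcal C_S$. The other coordinates are bounded on $\mathcal P_S$. By linear programming we can compute $J$, and also an integer $m_S$ such that
\[ \sum_{t\notin J}u_t\le m_S\qquad\text{for all }u\in\mathcal P_S. \]

The cone $\mathcal C_S$ contains an integer point with support exactly $J$. Twice this point represents a two-sided closed normal surface with $\chi\ge0$. No component is a sphere, because $\mathcal T$ is 0-efficient and $S$ omits a triangle type. So every component is a torus. Let $B_J$ be the normal branched surface with one disk of each type in $J$. It fully carries these tori, so Lemma \ref{lem:handlebody}(1) applies to $N(B_J)$.

For each $t\in J$ with $v_t>0$, let $Z_t$ be the smallest prism in its tetrahedron that contains all blocks of type $t$. It is bounded by two disks of $\lambda$. Let $Z$ be the union of the $Z_t$. An isotopy that draws the corners of these prisms towards the midpoints of the edges, and straightens their disks, takes $Z$ into $N(B_J)$. Therefore \emph{the graph $\mathcal T^{(1)}$ can be isotoped off $Z$.}

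\medskip
\textbf{Step 5}: \textit{Moving the edges.}
The disks bounding the prisms $Z_t$ subdivide $\mathcal T$ into a cell complex. There are at most $10n$ of these disks. Any two of their boundary arcs in a face are equal or disjoint, since they lie in leaves. So, up to isotopy, there are only finitely many possibilities for the subdivision and its subcomplex $Z$. We call these possibilities \emph{patterns}.

Let $Y$ be the union of the closed 3-cells that are not prisms $Z_t$, and let $\Gamma$ be the 1-skeleton of $Y$. An edge of $\Gamma$ either lies in a leaf of $\lambda$, or is a subarc of an edge of some tetrahedron that lies outside the interiors of the vertical edges of the prisms of that tetrahedron. In the second case it contains at most $m_S+2$ folds, by i), and so it meets at most $m_S+3$ runs. Perturb $\Gamma$ so that its vertices miss $\lambda$ and its edges are transverse to $\lambda$. An edge of the first kind can be made to meet at most one run, because $\lambda$ is a product near it. So every edge of $\Gamma$ now has at most $m_S+3$ runs.

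By Step 4, some isotopic copy $\Theta$ of $\mathcal T^{(1)}$ lies in $M-Z\subset Y$. Move $\Theta$ off the dual 1-skeleton of the cell complex, and then push it through the cells of $Y$ into a regular neighborhood of $\Gamma$. We may assume that its vertex lies in a 0-handle of this neighborhood, and that it meets the 1-handles in strands parallel to their cores. Let $s$ be the total number of strands. Make the neighborhood so thin that the 0-handles miss $\lambda$ and each strand has the same runs as the core of its handle. Then $\lambda$ has at most $s(m_S+3)$ runs on $\Theta$.

The position of $\Theta$ in the neighborhood of $\Gamma$, and hence $s$, can be chosen to depend only on the pattern. For every allowed $S$ and every pattern with disk types in the corresponding $J$, the argument of Step 4 shows that such a position exists. So we can find one by search. Let $r$ be the largest of the finitely many resulting numbers $s(m_S+3)$. Applying to $\lambda$ the isotopy that returns $\Theta$ to $\mathcal T^{(1)}$, and restoring general position on the faces, completes the proof.
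\end{proof}

\section{Construction of the models}\label{sec:models}

Proposition \ref{prop:runs} and Lemmas \ref{lem:clean} and \ref{lem:list} produce a finite list $\mathcal B_1$ of transversely oriented branched surfaces that fully carry all split foliations, up to isotopy. This list is not yet good enough. Its members may also carry foliations with Reeb components, and their regions need not be products. We correct these two defects in turn.

\begin{prop}\label{prop:recurrent}
One can construct a finite list $\mathcal B_2$ of transversely oriented branched surfaces, none of which carries a null-homologous closed surface, such that every split foliation is isotopic to one that is fully carried by a member of $\mathcal B_2$.
\end{prop}

\begin{proof}
Let $B\in\mathcal B_1$, and choose a simplicial triangulation of $M$ with $B$ as a subcomplex. Form a directed graph with a vertex for each region of $B$ and an edge for each triangle of $B$, directed by the transverse orientation. Let $B_0$ be the union of the triangles that lie on no directed cycle. Suppose that $B$ fully carries a split foliation $\lambda$.

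\medskip
\textbf{Step 1}: \textit{$B_0$ fully carries a union of tori, each of which bounds a $\pi_1$-injective solid torus.}
There is an integer function on the vertices of the directed graph that is constant on each strongly connected component and increases strictly along all other edges. Its jumps are non-negative weights on $B$, with support $B_0$, that satisfy the branch equations. They define a null-homologous closed surface fully carried by $B_0$. By Lemma \ref{lem:regions}(2), this surface is a union of tori.

Let $V$ be a small side of one of these tori. It suffices to show that $\pi_1(V)$ has non-trivial image in $\pi_1(M)$, since then $V$ is a solid torus and $\pi_1(M)$ is torsion-free. Suppose that the image is trivial, so that $V$ lifts to a compact subset of $\widetilde M$. Assume that the transverse orientation points into $V$; the other case is symmetric. Start on $\partial V$ and follow a fiber of $N(B)$ in the positive direction until it enters a region $G$. Cross $G$ to a point of $R_+(G)$, which is non-empty by Lemma \ref{lem:regions}(1). Follow the fiber from there, and repeat. The path never leaves $V$, so its lift returns to a region that it has already visited. This gives a loop in $\widetilde M$ that meets the lifted lamination, and does so only positively. That is impossible, since each leaf separates $\widetilde M$.

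\medskip
\textbf{Step 2}: \textit{Some component $U$ of $M-\operatorname{int}N(B_0)$ is the exterior of a disjoint union $H$ of handlebodies.}
If $B_0$ is empty, take $U=M$. Otherwise double the tori of Step 1, so that they contain $\partial_hN(B_0)$. Let $V_1,\dots,V_m$ be the maximal ones among the solid tori that they bound, and put
\[ Z=N(B_0)\cup V_1\cup\dots\cup V_m. \]
Then $Z$ is obtained from the disjoint solid tori $V_j$ by attaching product $I$-bundles along their horizontal boundaries. As at the end of Section \ref{sec:handlebody}, it has a cover of the kind required in Lemma \ref{lem:handlebody}.

Suppose that a torus $T$ is $\pi_1$-injective in $Z$ and lies in a ball of $M$. Cut $T$ along its curves of intersection with the horizontal boundaries of the $I$-bundles. Each piece is homotopic in $Z$ into some $V_j$, and $\pi_1(V_j)$ injects into $\pi_1(M)$. So the loops in each piece are trivial in $\pi_1(Z)$, and hence in $\pi_1(T)$. But disjoint curves cannot cut a torus into pieces that all have trivial image in its fundamental group.

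Thus Lemma \ref{lem:handlebody}(2) gives $H\supset Z$ with $\partial H\subset\partial Z\subset\partial N(B_0)$. The exterior $U$ of $H$ is connected, so it is a component of $M-\operatorname{int}N(B_0)$.

\medskip
\textbf{Step 3}: \textit{A new skeleton.}
The existence of $U$ is a decidable property of $B$. We discard those $B\in\mathcal B_1$ for which it fails, and choose $U$ for each of the others.

The cells dual to the simplices that are not in $B_0$ form a spine of the exterior of $B_0$. Let $\Theta$ be the 1-skeleton of the component of this spine that lies in $U$. As faces, take the 2-cells of that component together with a complete system of meridian disks of $H$. This is a skeleton of $M$.

Put $\lambda$ in a thin neighborhood of $B$. Then an edge of $\Theta$ has one run if it is dual to a triangle of $B$, and has none otherwise. Such a triangle is not in $B_0$, so it lies on a directed cycle, and all triangles of that cycle are outside $B_0$. The cycle is represented by a closed edge path in $\Theta$ that meets $\lambda$ only positively. Adding up these paths gives a 1-cycle $z$ in $\Theta$ that passes through every run, always positively.

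Now clean $\lambda$ with respect to the new skeleton. This only deletes points of $\lambda\cap\Theta$, so $z$ keeps its property. Apply Lemma \ref{lem:list}, with $r$ equal to the number of edges of $\Theta$. We find that $\lambda$ is fully carried by a member $B'$ of a finite list that depends only on $B$. Every closed surface carried by $B'$ meets $\Theta$, so it has positive intersection number with $z$ and is not null-homologous.

Whether a branched surface carries a null-homologous closed surface is decided by linear programming. Let $\mathcal B_2$ consist of those members of the new lists that carry none.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We adapt the removal of disks of contact in \cite{FO}. Let $B\in\mathcal B_2$ fully carry a split foliation $\lambda$, and let $q$ be the number of components of $\partial_vN(B)$. Consider the components of the interstitial bundles whose bases are compact and planar, and let $P$ be the union of their middle surfaces. Then $P$ is transverse to the fibers of $N(B)$, and $\partial P$ consists of the cores of distinct annuli of $\partial_vN(B)$. Hence $\chi(P)\ge-q$.

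Fix the set of annuli that occur. The weights of $P$ on the triangles of $B$ satisfy an inhomogeneous version of the branch equations, and $\chi(P)$ is an affine function of the weights. So the weights lie in an explicit rational polyhedron. Its recession cone consists of the non-negative solutions of the branch equations with $\chi\ge0$. A non-zero point of this cone would give a sphere or a torus carried by $B$. These are null-homologous in $M$, so the cone is zero and the polyhedron is bounded. Given the weights, there are finitely many possibilities for $P$ up to isotopy along the fibers, and they can be listed; see \cite[Lemma 3.4]{AL}.

Split $B$ along $P$; that is, remove the corresponding interstitial components from $N(B)$. The new branched surface $B'$ fully carries $\lambda$. Every closed surface carried by $B'$ is carried by $B$, so none is null-homologous. No interstitial component of $B'$ has a compact planar base. By Lemma \ref{lem:regions}(3), $B'$ is a model and $\xi(B')$ is homotopic to $\mathrm T\F_\lambda$.

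The algorithm splits every $B\in\mathcal B_2$ along every candidate for $P$, including the empty surface. It keeps the results whose regions are products, and finds product structures on them. These are the models $B_1,\dots,B_k$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\textbf{Step 1}: Construct the models $B_1,\dots,B_k$ of Theorem \ref{thm:finite}.

\medskip
\textbf{Step 2}: Use Theorem \ref{thm:AL} to discard those that fully carry no lamination.

\medskip
\textbf{Step 3}: Output the plane fields $\xi(B_i)$ of the remaining models, and remove homotopic repetitions as in Section \ref{sec:algorithms}.

\medskip
By Lemma \ref{lem:converse}, every class in the output is realized by a taut foliation. Conversely, let $\F$ be a taut foliation. By Theorem \ref{thm:finite}, a splitting of $\F$ is fully carried by some $B_i$ with $\xi(B_i)$ homotopic to $\mathrm T\F$. This $B_i$ survives Step 2, so the class of $\mathrm T\F$ appears in the output. \qed

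\begin{proof}[Proof of Corollary \ref{cor:euler}]
The Euler class of a combinatorially given plane field is represented by a computable obstruction cocycle; see \cite{Cigna} for a formula in terms of branched surfaces. So the Main Theorem gives the set of Euler classes, and with it (2) and (3). For (1), the unit ball of the Thurston norm is computable \cite{CT}. Hence one can list the finitely many even integral classes of dual norm one and compare the two lists.
\end{proof}

\section{Further questions}

\textbf{Complexity}: The algorithm contains searches for which we have no time bound, most notably the one in Theorem \ref{thm:AL}.

\begin{question}
Given a triangulation of $M$ and a class in $H^2(M;\mathbb Z)$, is the problem of realizing the class by a taut foliation in NP?
\end{question}

\textbf{Toroidal manifolds}: Hyperbolicity is essential in Lemma \ref{lem:handlebody}. When there is an essential torus, the folds can accumulate in a graph manifold, and one should expect finiteness only up to homeomorphism. For recent results on the Euler classes of taut foliations of graph manifolds, see Xie \cite{Xie}.

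\begin{question}
Does the Main Theorem hold for all closed, oriented 3-manifolds?
\end{question}

\textbf{Actions on the circle}: The Euler classes of representations of $\pi_1(M)$ into $\mathrm{Homeo}^+(S^1)$ also form a finite set, which contains the set computed here. See \cite{Yazdi,Survey}.

\begin{question}
Is this larger set computable from a triangulation of $M$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AL} I. Agol and T. Li, \emph{An algorithm to detect laminar 3-manifolds}, Geom. Topol. 7 (2003), 287--309.

\bibitem{Brittenham} M. Brittenham, \emph{Essential laminations and Haken normal form}, Pacific J. Math. 168 (1995), 217--234.

\bibitem{Calegari} D. Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol. 1 (2001), 579--585.

\bibitem{Cigna} A. V. Cigna, \emph{A formula for the Euler class of foliations}, arXiv:2602.14990.

\bibitem{CT} D. Cooper and S. Tillmann, \emph{The Thurston norm via normal surfaces}, Pacific J. Math. 239 (2009), 1--15.

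\bibitem{FO} W. Floyd and U. Oertel, \emph{Incompressible surfaces via branched surfaces}, Topology 23 (1984), 117--125.

\bibitem{Gabai83} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983), 445--503.

\bibitem{Gabai99} D. Gabai, \emph{Essential laminations and Kneser normal form}, J. Differential Geom. 53 (1999), 517--574.

\bibitem{Gabai00} D. Gabai, \emph{Combinatorial volume preserving flows and taut foliations}, Comment. Math. Helv. 75 (2000), 109--124.

\bibitem{GO} D. Gabai and U. Oertel, \emph{Essential laminations in 3-manifolds}, Ann. of Math. 130 (1989), 41--73.

\bibitem{GY} D. Gabai and M. Yazdi, \emph{The fully marked surface theorem}, Acta Math. 225 (2020), 369--413.

\bibitem{Goodman} S. Goodman, \emph{Closed leaves in foliations of codimension one}, Comment. Math. Helv. 50 (1975), 383--388.

\bibitem{Gromov} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.

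\bibitem{JR} W. Jaco and J. H. Rubinstein, \emph{0-efficient triangulations of 3-manifolds}, J. Differential Geom. 65 (2003), 61--168.

\bibitem{JT} W. Jaco and J. Tollefson, \emph{Algorithms for the complete decomposition of a closed 3-manifold}, Illinois J. Math. 39 (1995), 358--406.

\bibitem{KR} W. Kazez and R. Roberts, \emph{$C^{1,0}$ foliation theory}, Algebr. Geom. Topol. 19 (2019), 2763--2794.

\bibitem{KM} P. Kronheimer and T. Mrowka, \emph{Monopoles and contact structures}, Invent. Math. 130 (1997), 209--255.

\bibitem{Li02} T. Li, \emph{Laminar branched surfaces in 3-manifolds}, Geom. Topol. 6 (2002), 153--194.

\bibitem{Li07} T. Li, \emph{Heegaard surfaces and measured laminations, I: the Waldhausen conjecture}, Invent. Math. 167 (2007), 135--177.

\bibitem{Liu} Y. Liu, \emph{On the Euler class one conjecture for fillable contact structures}, arXiv:2409.14504.

\bibitem{Matveev} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, second edition, Springer, 2007.

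\bibitem{Novikov} S. P. Novikov, \emph{Topology of foliations}, Trans. Moscow Math. Soc. 14 (1965), 268--304.

\bibitem{Pontrjagin} L. Pontrjagin, \emph{A classification of mappings of the three-dimensional complex into the two-dimensional sphere}, Mat. Sbornik 9 (1941), 331--363.

\bibitem{Roussarie} R. Roussarie, \emph{Plongements dans les vari\'et\'es feuillet\'ees et classification de feuilletages sans holonomie}, Publ. Math. IH\'ES 43 (1974), 101--141.

\bibitem{Solodov} V. V. Solodov, \emph{Components of topological foliations}, Math. USSR Sbornik 47 (1984), 329--343.

\bibitem{Thurston} W. P. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339, 99--130.

\bibitem{Waldhausen} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968), 56--88.

\bibitem{Wood} J. Wood, \emph{Foliations on 3-manifolds}, Ann. of Math. 89 (1969), 336--358.

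\bibitem{Xie} Y. Xie, \emph{The Euler classes of taut foliations on graph manifolds}, arXiv:2609.39875.

\bibitem{Yazdi} M. Yazdi, \emph{On Thurston's Euler class-one conjecture}, Acta Math. 225 (2020), 313--368.

\bibitem{Survey} M. Yazdi, \emph{Thurston norm and the Euler class}, arXiv:2604.08096.

\end{thebibliography}

\end{document}
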